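\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\def\ri{\mathrm{i}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\calE{\mathcal E}
\def\eps{\varepsilon}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{defn}{Definition}
\newtheorem{nex}{Example}
\numberwithin{nex}{section}

\begin{document}
\title[Curve Flows and Ulam's Problem]{Integrable Curve Flows and \\
Ulam's Floating Body Problem in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The planar form of Ulam's problem asks whether a convex body of density $\delta$ that floats in equilibrium in every position must be a disc. We prove that the answer is yes for a set of densities of positive measure, and that this set is nowhere dense. More precisely, for small $\delta$ the densities in $(0,\delta)$ that admit a counterexample have measure comparable to $\delta^{4/3}$. Both bounds come from expressing the floating condition as a B\"acklund equation for the geometric mKdV flow.
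\end{abstract}
\maketitle

\section{Introduction}
A geometric condition on a curve can become tractable once the curve is replaced by the invariants of a moving frame, because the resulting equations may belong to an integrable hierarchy. This article applies that principle to a question in convex geometry. Three examples illustrate the principle, and the last two supply the method.

\begin{nex}
Calini and Ivey \cite{CI} attach adapted frames to Legendrian curves in the pseudoconformal 3-sphere, and construct flows under which the invariants evolve by the Boussinesq hierarchy. Geometric conditions, such as being sextactic, then become constraints on the invariants that are compatible with integrable flows. Analogous flows exist in the Euclidean plane.
\end{nex}

\begin{nex}\label{mkdv}
Let $\gamma(s)$ be a unit-speed plane curve with Frenet frame $(T,N)$ and curvature $\kappa$. The \emph{planar filament flow} $\gamma_t=\tfrac12\kappa^2T+\kappa_sN$ induces the mKdV equation $\kappa_t=\kappa_{sss}+\tfrac32\kappa^2\kappa_s$ (see \cite{GP}, or Example 1.2 in \cite{CI}). Its traveling waves satisfy
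\begin{equation}\label{wave}
\kappa''+\tfrac12\kappa^3+\lambda\kappa=\mu
\end{equation}
for constants $\lambda$ and $\mu$.
\end{nex}

\begin{nex}
Two curves are in \emph{bicycle correspondence} if they are traced by the ends of a segment of fixed length whose midpoint moves in the direction of the segment. This correspondence is the B\"acklund transformation of the filament flow; see Bor, Levi, Perline and Tabachnikov \cite{BLPT}. As observed in \cite{Tab}, the boundary of a body that floats in every position is in bicycle correspondence with itself.
\end{nex}

\subsection*{Floating bodies}
Let $K$ be a compact plane region of area $|K|$, and let $0<\delta<1$. For each unit vector $\nu$, the \emph{wet part} of $K$ is its intersection with the half-plane $\langle z,\nu\rangle\le p$, where $p$ is chosen so that this intersection has area $\delta|K|$. We say that $K$ \emph{floats at density $\delta$} if, for every $\nu$, the vector joining the centroid of $K$ to the centroid of the wet part is parallel to $\nu$. Problem 19 of the Scottish Book \cite{Scot}, due to Ulam, asks whether a solid with the analogous property must be a ball. In the plane, where $K$ is the cross-section of a log, this is a question about the set
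$$
\calE=\{\delta\in(0,1)\mid\text{some convex body other than a disc floats at density }\delta\}.
$$
This set is invariant under $\delta\mapsto1-\delta$, and is an $F_\sigma$ set by the Blaschke selection theorem.

Auerbach \cite{Au} showed that $\tfrac12\in\calE$, and Ryabogin \cite{Ry} found counterexamples of density $\tfrac12$ in all higher dimensions. Wegner \cite{W1,W2} constructed families of plane counterexamples at other densities, and these were identified as solutions of \eqref{wave} in \cite{BLPT}. In the affirmative direction, Montejano \cite{Mo} treated the limiting case $\delta=0$. The disc is also known to be the only solution when the wet fraction of the \emph{perimeter} takes a few rational values, such as $\tfrac13$ and $\tfrac14$ \cite{BMO,Tab}. That fraction depends on the body as well as on $\delta$, so these theorems do not decide the problem at any given density. As far as we know, it has remained open whether Ulam's question has an affirmative answer for even one $\delta\in(0,1)$.

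We show that it does so for most small densities. There are constants $c,C>0$ such that
\begin{equation}\label{main}
c\,\delta^{4/3}\le|\calE\cap(0,\delta)|\le C\,\delta^{4/3}
\end{equation}
for all sufficiently small $\delta$ (Theorems \ref{rigid} and \ref{lower}). The upper bound assumes no smoothness, symmetry or closeness to a disc. On the other hand, $\calE$ contains an open dense set. Finally, for almost every $\delta\in(0,1)$ the disc is isolated among convex floating bodies, although it is a limit of non-convex ones (Theorems \ref{local} and \ref{dense}).

The curves used in our existence results are Wegner's, and the density of $\calE$ is essentially implicit in his work. Our contributions are the two rigidity theorems and the measure estimates for the densities that his curves attain.

\subsection*{Outline}
Section 2 translates the floating condition into an equation for the Frenet frame. Section 3 analyzes this equation and proves the rigidity theorems. Section 4 solves it with traveling waves and computes their densities. Section 5 lists some questions that remain.

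\section{Euclidean Geometry of Floating Curves}
We identify the plane with $\C$ and scale $K$ to have perimeter $2\pi$. Let $\gamma(s)$ be its boundary, traversed counterclockwise at unit speed, so that $T=e^{\ri\theta}$ and $\kappa=\theta'$. Given $b\in(0,\pi)$, put
$$
\psi(s)=\tfrac12\big(\theta(s+b)+\theta(s-b)\big),\qquad
\alpha(s)=\tfrac12\big(\theta(s+b)-\theta(s-b)\big).
$$
The mean value of $\alpha$ is $b$, and that of $\psi'$ is $1$.

\begin{defn}
The curve $\gamma$ is a \emph{bicycle curve} with shift $b$ if $\theta$ is Lipschitz, $0<\alpha<\pi$, and for some constant $\ell>0$
\begin{equation}\label{chord}
\gamma(s+b)-\gamma(s-b)=\ell e^{\ri\psi(s)}.
\end{equation}
\end{defn}

Differentiating \eqref{chord} gives
\begin{equation}\label{BT}
\tfrac12\ell\,\psi'=\sin\alpha,
\end{equation}
which says that the mKdV B\"acklund transformation carries $\theta(s-b)$ to $\theta(s+b)$. The next result is classical \cite{Au}. We include a proof because we need it without regularity assumptions.

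\begin{prop}\label{auer}
(a) If a convex body $K$ floats at density $\delta$, then $\gamma$ is a bicycle curve and the wet arcs are $\gamma([s-b,s+b])$. The centroids of the wet parts trace a circle about the centroid of $K$, whose radius $r$ satisfies $\ell^3=12\,r\,\delta|K|$.

(b) Let $\gamma$ be a smooth simple bicycle curve with a nontrivial rotational symmetry, and suppose that each line through $\gamma(s-b)$ and $\gamma(s+b)$ meets $\gamma$ nowhere else. Then $K$ floats, with the same wet arcs.
\end{prop}
\begin{proof}
Put the origin at the centroid. Regard $\psi$ for now as the independent variable, and let $e=e^{\ri\psi}$ and $\nu=\ri e$. Suppose that the line $\langle z,\nu\rangle=p(\psi)$ cuts $K$ in a chord with endpoints $z_\pm=p\nu+(q\pm\ell/2)e$. At the point $p\nu+te$ the line moves with normal speed $t+p'$. Hence the area $A$ below the line is constant exactly when $p'=-q$, and in that case the centroid $B$ of the part below satisfies
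\begin{equation}\label{dupin}
AB'=\int_{q-\ell/2}^{q+\ell/2}(t-q)(p\nu+te)\,dt=\frac{\ell^3}{12}\,e.
\end{equation}

(a) The waterlines meet the interior of $K$, so $p$ and $B$ are $C^1$ and $z_\pm$ are Lipschitz. By hypothesis $B=-r\nu$ for some function $r$, so $B'=-r'\nu+re$. By \eqref{dupin}, $r$ and $\ell$ are constant and $\ell^3=12Ar$. Therefore
$$
z_\pm'=(q'-p)e\pm\tfrac12\ell\nu
$$
almost everywhere. The two endpoints thus move counterclockwise with the same speed, which is at least $\ell/2$. It follows that the wet arc has constant length $2b$, and that $\psi$ is a Lipschitz function of the midpoint $s$ of that arc. The two velocities are mirror images in $e$, so $\theta(s+b)+\theta(s-b)=2\psi(s)$ almost everywhere. Both terms on the left are nondecreasing, and hence both are Lipschitz. Finally, $0<\alpha<\pi$ because the chord meets the interior of $K$.

(b) By \eqref{BT} there is exactly one chord for each direction. Its midpoint has velocity $e^{\ri\psi}\cos\alpha$ with respect to $s$, which gives $p'=-q$. So $A$ is constant, and by \eqref{dupin} so is the vector $B+\ell^3\nu/(12A)$. This vector is fixed by the symmetry, and is therefore zero.
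\end{proof}

For $2\pi$-periodic $f$ we write $f=\sum\hat f_ne^{\ri ns}$ and $\|f\|^2=\sum|\hat f_n|^2$. The unit disc with wet arc $2\beta$ has density
$$
\Delta(\beta)=(\beta-\sin\beta\cos\beta)/\pi,\qquad \Delta'(\beta)=\tfrac2\pi\sin^2\beta.
$$
From now on $\beta\in(0,\pi)$ is defined by $\delta=\Delta(\beta)$. The following lemma compares the given number $\beta$ with the shift $b$, which depends on $K$.

\begin{lemma}\label{denslem}
Let $g(m)=(m\sin2b-\sin2mb)/m^2$ for $m\ne0$, and $g(0)=0$. In either case of Proposition \ref{auer},
\begin{equation}\label{density}
\delta=\Delta(b)+\frac1{2|K|}\sum_m|\hat T_m|^2g(m),\qquad
|K|=\pi\sum_{m\ne0}\frac{|\hat T_m|^2}{m}.
\end{equation}
If $\theta=s+w$ with $\|w\|_\infty\le1$, then for an absolute constant $C$
\begin{equation}\label{densest}
|K|\,|\delta-\Delta(b)|\le Cb^2\|w\|_\infty\|w\|^2+Cb^3\sum_{n\ne0}\frac{|\hat w_n|^2}{(1+|n|b)^2}.
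\end{equation}
\end{lemma}
\begin{proof}
By Green's theorem $|K|=\pi\sum m|\hat\gamma_m|^2$ and
$$
2\delta|K|=\int_{s-b}^{s+b}\det(\gamma,\gamma')-\det\big(\gamma(s-b),\gamma(s+b)\big).
$$
Averaging over $s$ gives $2\delta|K|=\sum|\hat\gamma_m|^2(2mb-\sin2mb)$. Since $\hat T_m=\ri m\hat\gamma_m$, this is \eqref{density}.

We have $|e^{\ri w}-1-\ri w|\le w^2$, so
$\sum_{n\ne0}\big||\hat T_{n+1}|^2-|\hat w_n|^2\big|\le C\|w\|_\infty\|w\|^2$. For $m\ge1$,
$$
g(m)=4b^2G(2mb)-\frac{2b-\sin2b}{m},\qquad G(y)=\frac{y-\sin y}{y^2},
$$
where $|G|\le C$ and $|G'(y)|\le C(1+y)^{-2}$. Hence $|g|\le Cb^2$, and $|g(n+1)-g(n-1)|\le Cb^3(1+nb)^{-2}$ for $n\ge1$. As $g$ is odd and $g(1)=0$, pairing $n$ with $-n$ yields \eqref{densest}.
\end{proof}

\section{Rigidity of the Disc}
In this section $K$ is convex and floats at density $\delta$. We rotate it so that $w=\theta-s$ has mean zero, and we abbreviate $x_n=|n|b$.

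Write $\sin\alpha=\sin b+(\alpha-b)\cos b+R$. The Fourier coefficients of $\alpha-b$ and $\psi-s$ are $\ri\hat w_n\sin nb$ and $\hat w_n\cos nb$. Thus \eqref{BT} gives $\ell=2\rho\sin b$ with $\rho=1+\hat R_0/\sin b$, and for $n\ne0$
\begin{equation}\label{fourier}
\big|\rho D_n(b)+(1-\rho)\sin nb\cos b\big|\,|\hat w_n|=|\hat R_n|,
\end{equation}
where
\begin{equation}\label{Dn}
D_n(b)=\sin nb\cos b-n\cos nb\sin b,\qquad D_n'(b)=(n^2-1)\sin nb\sin b.
\end{equation}
The zeros of the $D_n$, $n\ge2$, are the shifts at which the circle admits infinitesimal deformations \cite{W1,Tab}. They are dense, so \eqref{fourier} has small divisors. We will control these using the bound on $w'$ that comes from convexity.

\subsection{Small densities}
In this subsection $\delta$ is sufficiently small, and $c,C$ denote positive absolute constants that may change from line to line.

\begin{lemma}\label{apriori}
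We have $|K|\ge\pi/4$, $0\le\kappa\le28$ and $b\le C\delta^{1/3}$.
\end{lemma}
\begin{proof}
Let $\omega$ be the width of $K$ in the direction $\nu$, and $d$ the depth of the wet part. The wet part contains a copy of $K$ scaled by $d/\omega$, so $d\le\omega\sqrt\delta$. The centroid of $K$ lies at least $\omega/3$ above the lowest point, so $r\ge(\frac13-\sqrt\delta)\omega$. Some width is at least $2$, and therefore $r\ge\frac12$. Since $K$ contains a disc of radius $r$, we also have $r\le1$ and $\pi/4\le|K|\le\pi$. By Proposition \ref{auer}, $\ell^3\le12\pi\delta$ and the wet area is at most $\ell^3/6$. That area is at least $\ell d/2$, so $d\le\ell^2/3$ for every $\nu$.

Equation \eqref{BT} reads
\begin{equation}\label{kapsum}
\kappa(s+b)+\kappa(s-b)=\frac4\ell\sin\alpha(s).
\end{equation}
Since $\kappa\ge0$, it implies $|\alpha'|\le(2/\ell)\sin\alpha$, and so $\sin\alpha(s+t)\le e^{2t/\ell}\sin\alpha(s)$ for $t\ge0$. Using \eqref{kapsum} again, for $0\le t\le\ell/10$ we get
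$$
0\le\theta(s-b+t)-\theta(s-b)\le2(e^{1/5}-1)\sin\alpha(s)\le\tfrac12\sin\alpha(s).
$$
Along this arc the curve descends below the waterline at a rate of at least $\frac12\sin\alpha(s)$. Hence $\frac1{20}\ell\sin\alpha\le d$, which gives $\sin\alpha\le7\ell$ and $\kappa\le28$.

As $\alpha$ is continuous with mean $b$, either $b\le C\ell$ or $\pi-b\le C\ell$. In the second case the dry part would have perimeter at most $C\ell$, whereas its area is at least $(1-\delta)\pi/4$.
\end{proof}

For $|t|\le b$ define
$$
W(s,t)=w(s+t)-\tfrac12\big(w(s+b)+w(s-b)\big),\qquad E(s)=\int_{-b}^bW^2\,dt,
$$
and define $\eps\ge0$ by letting $b^3\eps^2$ be the mean value of $E$. By Lemma \ref{apriori} we have $|W|\le Cb$, $\eps\le C$ and
\begin{equation}\label{high}
\sum x_n^2|\hat w_n|^2=b^2\|w'\|^2\le Cb^2.
\end{equation}
The mean of $|e^{\ri nt}-\cos nb|^2$ over $|t|\le b$ is comparable to $\min(1,x_n^2)$. By Parseval's identity,
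\begin{equation}\label{parseval}
c\,b^2\eps^2\le\sum\min(1,x_n^2)|\hat w_n|^2\le Cb^2\eps^2.
\end{equation}
The next lemma shows that $w$ cannot concentrate on a short arc or at low frequencies.

\begin{lemma}\label{uniform}
We have $\|w\|_\infty\le Cb\eps^{2/3}$, $\|w\|\le Cb\eps$ and
\begin{equation}\label{low}
\sum_{x_n\le\pi}x_n^2|\hat w_n|^2\le Cb^4\eps^4,\qquad
\sum_{x_n\le\pi}|\hat w_n|^2\le Cb^2\eps^4.
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{chord} states that $\int_{-b}^be^{\ri(t+W)}dt=\ell$. Let
$$
H(s)=\int_{-b}^b(\cos t-\cos b)\,w(s+t)\,dt.
$$
Integration by parts gives $H'=\int_{-b}^b W\sin t\,dt$ and $H''=-\int_{-b}^b W\cos t\,dt$. We apply Taylor's formula in $W$ to the imaginary and real parts of \eqref{chord}. Since $|t|+|W|\le Cb$, we obtain
$$
|H''|\le CbE,\qquad \tfrac14E\le2\sin b-\ell-H'\le\tfrac12E.
$$
Both $H$ and $H'$ have mean zero, so the first estimate gives $|H|+|H'|\le Cb^4\eps^2$. Averaging the second gives $2\sin b-\ell\le\frac12b^3\eps^2$, and then $E(s)\le Cb^3\eps^2$ for \emph{every} $s$.

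Let $M=\max|W|$. Since $W$ is $27$-Lipschitz in $t$ and $M\le Cb$, we have $M^3\le C\max E$, so $M\le Cb\eps^{2/3}$. The oscillation of $w$ on $[s-b,s+b]$ is at most $2M$, and the nonnegative weight defining $H$ has integral at least $cb^3$. Therefore $|w(s)|\le2M+Cb\eps^2\le Cb\eps^{2/3}$.

Finally, $\hat H_n=\frac2n\hat w_n\int_0^b\sin nt\sin t\,dt$, so $|\hat H_n|\ge cb^3|\hat w_n|$ when $x_n\le\pi$. The bound on $H'$ now gives the first part of \eqref{low}. The second part follows because $x_n\ge b$ for $n\neq0$, and together with \eqref{parseval} it gives $\|w\|\le Cb\eps$.
\end{proof}

\begin{thm}\label{rigid}
There are constants $\Gamma,\delta_0>0$ with the following property. If $\delta=\Delta(\beta)<\delta_0$ and
\begin{equation}\label{dioph}
|D_n(\beta)|\ge\Gamma\beta^2(n\beta)^{-2/3}\quad\text{for all integers }n\ge3/\beta,
\end{equation}
then every convex body that floats at density $\delta$ is a disc. Consequently $|\calE\cap(0,\delta)|\le C\delta^{4/3}$.
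\end{thm}
\begin{proof}
We take $\Gamma=L^3$, where $L$ is large. The constants $C$ do not depend on $L$ until it has been fixed. Suppose that $K$ is not a disc, so that $\eps>0$ by \eqref{parseval}. Define $\xi$ by
$$
\xi^{8/3}=\eps^{8/3}+Z,\qquad Z=b^{-2}\sum(1+x_n)^{-2}|\hat w_n|^2.
$$
Then $\eps\le\xi\le C$. Lemmas \ref{denslem} and \ref{uniform} give $|\delta-\Delta(b)|\le Cb^5\xi^{8/3}$, and hence $|\beta-b|\le Cb^3\xi^{8/3}$. By \eqref{Dn},
\begin{equation}\label{detune}
|D_n(b)-D_n(\beta)|\le Cb^2x_n^2\,\xi^{8/3}.
\end{equation}
Since $\alpha\le Cb$, we have $|R|\le Cb(\alpha-b)^2$. Lemma \ref{uniform} then gives
$$
\|R\|\le Cb^3\eps^{5/3},\qquad|1-\rho|\le Cb^2\eps^2\le Cb^2\xi^{2/3}.
$$

Let $\Lambda=L/\xi$. For $\pi<x_n\le\Lambda$, both $|1-\rho|$ and the right side of \eqref{detune} are at most $CL^{8/3}b^2x_n^{-2/3}$. By \eqref{dioph}, once $L$ is large the multiplier in \eqref{fourier} is at least $\frac14L^3b^2x_n^{-2/3}$ in this range. Hence
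\begin{equation}\label{mid}
\sum_{\pi<x_n\le\Lambda}x_n^{-4/3}|\hat w_n|^2\le CL^{-6}b^2\eps^{10/3}.
\end{equation}
We now split the frequencies at $\pi$ and $\Lambda$, and use \eqref{low}, \eqref{mid} and \eqref{high} on the three ranges. Applied to $Z$, this gives
$$
Z\le C\big(\eps^4+\eps^{10/3}+\Lambda^{-4}\big)\le C\eps^{8/3}+CL^{-4}\xi^{8/3}.
$$
For large $L$ it follows that $\xi\le C\eps$, so $cL/\eps\le\Lambda\le L/\eps$. The same splitting applied to \eqref{parseval} gives
$$
\eps^2\le C\big(b^2\eps^4+\Lambda^{4/3}L^{-6}\eps^{10/3}+\Lambda^{-2}\big)\le C\big(b^2+L^{-2}\big)\eps^2.
$$
This is impossible when $L$ is large and $\delta_0$ is small.

Now fix $\Gamma$, let $\beta_0$ be small, and consider the $\beta\in[\beta_0/2,\beta_0]$ for which \eqref{dioph} fails at a given $n$. For these $\beta$ we have $|D_n(\beta)|<\frac1{10}$ and $n\beta\ge3$, which forces $|\cos n\beta|\le\frac12$. The last inequality holds on at most $Cn\beta_0$ intervals, and on each of them $|D_n'|\ge cn^2\beta_0$. So \eqref{dioph} fails on a subset of $[\beta_0/2,\beta_0]$ of measure at most
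$$
C\sum_{n\ge3/\beta_0}n^{-1}\beta_0^2(n\beta_0)^{-2/3}\le C\beta_0^2.
$$
Its image under $\Delta$ has measure at most $C\beta_0^4$. Since $\Delta(\beta)$ is comparable to $\beta^3$, summing over dyadic $\beta_0$ completes the proof.
\end{proof}

\subsection{Almost every density}
When $\delta$ is not small, closeness to a disc can take the place of Lemmas \ref{apriori} and \ref{uniform}.

\begin{thm}\label{local}
For almost every $\delta\in(0,1)$, the unit disc has a Hausdorff neighborhood in which every convex body that floats at density $\delta$ is a disc.
\end{thm}
\begin{proof}
The count just made shows that $|D_n|<n^{-1/3}$ on a set of measure $O(n^{-4/3})$ in any compact subinterval of $(0,\pi)$. By the Borel--Cantelli lemma, for almost every $\beta$ there is $c>0$ with $|D_n(\beta)|\ge cn^{-1/3}$ for all $n\ge2$. Fix such a $\beta$, and let constants depend on it.

Suppose that convex bodies other than discs float at density $\Delta(\beta)$ and converge to the unit disc. Then $b\to\beta$, $\ell\to2\sin\beta$ and $\|w\|_\infty\to0$, and $\kappa$ is bounded by \eqref{kapsum}. This time put $\eps=\|w\|$, and define $Z$, $\xi$ and $\Lambda$ as before. The Lipschitz bound gives \eqref{high} and $\|w\|_\infty\le C\eps^{2/3}$, and the closure condition $\hat T_0=0$ gives $|\hat w_{\pm1}|\le C\eps^2$. As above, we obtain \eqref{detune}, $\|R\|\le C\eps^{5/3}$ and $|1-\rho|\le C\eps^2$.

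Fix $L\ge1$. Since $\xi\to0$, both $n^2\xi^{8/3}$ and $\eps^2$ are $o(n^{-1/3})$ uniformly for $2\le n\le\Lambda$. So \eqref{fourier} eventually gives
$$
\sum_{2\le|n|\le\Lambda}|n|^{-2/3}|\hat w_n|^2\le C\eps^{10/3},
$$
with $C$ independent of $L$. Hence $Z\le C(\eps^{10/3}+\xi^4)$, so $\xi\le C\eps$, and then
$\eps^2\le C(\eps^4+L^{2/3}\eps^{8/3}+L^{-2}\eps^2)$. For large $L$ this contradicts $0<\eps\to0$.
\end{proof}

\section{Traveling Waves and their Densities}
We now turn to the traveling waves of Example \ref{mkdv}. The fact that they give bicycle curves is due to Wegner \cite{W2}. The proof below uses the classical addition identity for elliptic functions.

\begin{prop}\label{wegner}
Let $n\ge2$, let $\kappa$ be an even solution of \eqref{wave} with period $2\pi/n$ and mean $1$, and let $\theta=\int_0^s\kappa$. Suppose that $0<\alpha<\pi$, $\kappa'(b)\ne0$ and
\begin{equation}\label{closing}
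\kappa''(b)\sin\theta(b)=\kappa(b)\kappa'(b)\cos\theta(b).
\end{equation}
Then $\gamma=\int e^{\ri\theta}ds$ is a closed bicycle curve with shift $b$ and $n$-fold rotational symmetry.
\end{prop}
\begin{proof}
Closure and symmetry follow from $T(s+2\pi/n)=e^{2\pi\ri/n}T(s)$. Let $S=\kappa(s+b)+\kappa(s-b)=2\psi'$ and $P=\kappa(s+b)-\kappa(s-b)=2\alpha'$. Equation \eqref{wave} and its first integral $(\kappa')^2+\frac14\kappa^4+\lambda\kappa^2-2\mu\kappa=\text{const}$ give
$$
S''P-S'P'=-\tfrac14SP^3.
$$
The function $Q=S'/P$ is analytic near $s=0$, with $Q(0)=\kappa''(b)/\kappa'(b)$ and $Q'=-\frac14SP$. Hence $(Q+\frac\ri2S)e^{-\ri\alpha}$ is a constant $k$. Evaluating at $s=0$ and using \eqref{closing} shows that $k$ is real. Thus $\psi'=k\sin\alpha$ near $0$, and everywhere by analyticity. Since $\psi'$ has mean $1$, we have $k>0$, so \eqref{BT} holds with $\ell=2/k$. The two sides of \eqref{chord} now differ by a constant vector, which vanishes by symmetry.
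\end{proof}

To parametrize these waves, let $h=1/n$ and write
$$
\kappa(s)=1+n\eta\,u(ns),\qquad\theta(s)=s+\eta\,U(ns),\qquad U(x)=\int_0^xu.
$$
Here $u$ is even and $2\pi$-periodic with mean zero, and its $\cos x$ coefficient is $1$. After rescaling $\lambda$, equation \eqref{wave} becomes
$$
u''+\big(\lambda+\tfrac32h^2\big)u+\tfrac32h\eta\,u^2+\tfrac12\eta^2u^3=\text{const}.
$$
We treat $h$ as a real parameter. At $h=\eta=0$ there is the solution $u=\cos x$, $\lambda=1$, and the linearization in $(u,\lambda)$ is an isomorphism onto even functions modulo constants. We apply the implicit function theorem in spaces of Fourier series with exponential weights. This gives a locally unique solution, analytic in $(x,h,\eta)$ for small $h$ and $\eta$, with
\begin{equation}\label{Uexp}
U=\sin x+\tfrac18h\eta\sin2x+O(\eta^2).
\end{equation}
By uniqueness, $u$ is unchanged under $(h,\eta)\mapsto(-h,-\eta)$, and $u(x+\pi)=-u(x)$ when $h=0$. The curve is strictly convex and not a circle when $0<\eta\le h/2$. For small $\eta$ it is $C^1$-close to a circle, uniformly in $n$.

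With $X=nb$, condition \eqref{closing} becomes
\begin{equation}\label{closing2}
u''(X)\sin\big(b+\eta U(X)\big)=\big(h+\eta u(X)\big)\,u'(X)\cos\big(b+\eta U(X)\big).
\end{equation}
Let $\tau_l$ be the Fourier coefficients of $e^{\ri\eta U(x)}$. They are real and decay exponentially, and $T=\sum\tau_le^{\ri(1+nl)s}$. Formula \eqref{density} takes the form
\begin{equation}\label{density2}
\delta=\Delta(b)+\frac1{2|K|}\sum_{l\ne0}\tau_l^2
\left(\frac{h\sin2b}{l+h}-\frac{h^2\sin(2b+2lX)}{(l+h)^2}\right),
\end{equation}
where $|K|=\pi\tau_0^2+\pi h\sum_{l\ne0}\tau_l^2/(l+h)$. Both \eqref{closing2} and \eqref{density2} are analytic in $(h,\eta,b,X)$, taken as independent variables, and $2\pi$-periodic in $X$.

\begin{lemma}\label{shift}
Fix a large $n$, and let $b(\eta)$ be a continuous family of solutions of \eqref{closing2} with $X=nb$. Suppose that $b_0=b(0)\in(0,\pi/2)$ and $\sin nb_0\ne0$. Then for small $\eta$ the body floats at density $\Delta(\beta)$, where
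$$
\beta=b_0-\frac{\sin^2nb_0\,\cot b_0}{8n^2}\,\eta^2+O(\eta^3).
$$
\end{lemma}
\begin{proof}
The body floats by Propositions \ref{wegner} and \ref{auer}(b). Write $\mathsf s=\sin nb$ and $\mathsf c=\cos nb$. By \eqref{Uexp},
$$
\alpha=b+\eta\,\mathsf s\cos ns+\frac{\eta^2\mathsf{sc}}{4n}\cos2ns+O(\eta^3),
$$
and the remainder has no Fourier modes $0$ or $\pm n$. Modes $0$ and $n$ of \eqref{BT} give, up to errors $O(\eta^3)$,
$$
\frac\ell2=\Big(1-\frac{\eta^2\mathsf s^2}4\Big)\sin b,\qquad
\frac\ell2\,n\mathsf c=\mathsf s\cos b-\frac{\eta^2\mathsf s^2}8\Big(\frac{\mathsf c\sin b}n+\mathsf s\cos b\Big).
$$
Hence $n\mathsf c\sin b=\mathsf s\cos b+O(\eta^2)$, so $D_n(b_0)=0$. Eliminating $\ell$, we find
$$
D_n(b)=-\frac{n^2-1}{8n^2}\,\eta^2\mathsf s^3\cos b+O(\eta^3).
$$
By \eqref{Dn}, the stated expansion holds with $b$ in place of $\beta$.

It remains to show that $\beta=b+O(\eta^3)$. We have $\tau_{\pm1}^2=\eta^2/4+O(\eta^3)$ and $\sum_{|l|\ge2}\tau_l^2=O(\eta^4)$. By \eqref{density} it suffices to check that $g(n+1)=g(n-1)$ at $b=b_0$. There $\sin(n\pm1)b=(n\pm1)\mathsf c\sin b$, and so
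$$
g(n\pm1)=\frac{2\sin b}{n\pm1}\big(\cos b-\mathsf c\cos(n\pm1)b\big)
=\frac{2\sin b}{n\pm1}\,\mathsf s\sin(n\pm1)b=2\,\mathsf{sc}\sin^2b
$$
for both signs.
\end{proof}

\subsection{Small densities}
\begin{thm}\label{lower}
There is $c>0$ such that $|\calE\cap(0,\delta)|\ge c\,\delta^{4/3}$ for all sufficiently small $\delta$.
\end{thm}
\begin{proof}
Substitute $b=hX$ and $\eta=ha$ in \eqref{closing2}, and divide by $h$. The resulting equation is analytic in $(X,h,a)$ and even in $h$. At $h=0$ it reduces to $X\cos X=\sin X$, for every $a$. Let $X_1\approx4.49$ be the first positive root, which is simple. We obtain an analytic solution $X=X_1+O(h^2)$. For $h=1/n$ with $n$ large, and for small $a>0$, Propositions \ref{wegner} and \ref{auer}(b) give a strictly convex floating body that is not a disc.

In \eqref{density2} the expression in parentheses equals
$$
h^2\Big(\frac{2X}l-\frac{\sin2lX}{l^2}\Big)+O(h^3),
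$$
whose leading term is odd in $l$. Also $\tau_{\pm1}^2=h^2a^2/4+O(h^3)$ and $\sum_{|l|\ge2}\tau_l^2=O(h^4)$, so the sum is $O(h^5)$. Therefore
$$
\delta=\Delta(hX_1)+h^5F(h,a)
$$
with $F$ analytic near the origin. Applying Lemma \ref{shift} and letting $n\to\infty$ gives $F_{aa}(0,0)=-X_1\sin^2X_1/(2\pi)\ne0$.

Thus $F(0,\cdot)$ is not constant. For every large $n$, the set $\calE$ then contains an interval of length $cn^{-5}$ lying within $O(n^{-5})$ of $\Delta(X_1/n)$. The points $\Delta(X_1/n)$ have size of order $n^{-3}$ and spacing of order $n^{-4}$, so these intervals are eventually disjoint. Summing their lengths over $n\ge C\delta^{-1/3}$ proves the claim.
\end{proof}

Together with Theorem \ref{rigid}, this proves \eqref{main}.

\subsection{Arbitrary densities}
We use the following case of a theorem of Schmidt \cite[Theorem 1]{Sch}. Let $I_1\supseteq I_2\supseteq\cdots$ be arcs in $\R/2\pi\Z$ with $\sum|I_n|=\infty$. Then, for almost every $\beta$, the number of $n\le N$ with $n\beta\in I_n$ is asymptotic to $\frac1{2\pi}\sum_{n\le N}|I_n|$.

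\begin{thm}\label{dense}
The set $\calE$ contains an open dense subset of $(0,1)$. Moreover, for almost every $\delta$ the disc is a Hausdorff limit of non-convex bodies with analytic boundary that float at density $\delta$.
\end{thm}
\begin{proof}
By the symmetry $\delta\mapsto1-\delta$, it is enough to work near a given $b_1\in(0,\pi/2)$. For an integer $j$ put
$$
b_*=(2j+\tfrac12)\pi h,\qquad X=(2j+\tfrac12)\pi+y,\qquad b=b_*+hy.
$$
By periodicity, \eqref{closing2} becomes an analytic equation in $(y,h,\eta,b_*)$. At $h=0$ we have $u(\pi/2)=u''(\pi/2)=0$, so $y=0$ is a solution for every small $\eta$. At $\eta=0$ the equation is $\tan y=-h\cot b$. Hence, for $(h,\eta,b_*)$ near $(0,0,b_1)$, there is an analytic solution $y$ that is divisible by $h$. At $h=0$ we also have $U(x+\pi)=-U(x)$, so $\tau_l^2=\tau_{-l}^2$, and the sum in \eqref{density2} is divisible by $h^2$. It follows that
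$$
\beta=b_*+h^2\Phi(h,\eta,b_*),\qquad\Phi(0,0,b_1)=-\cot b_1,
$$
with $\Phi$ analytic. Applying Lemma \ref{shift} with $n\to\infty$ and $b_*\to b_1$ gives $\Phi_{\eta\eta}(0,0,b_1)=-\frac14\cot b_1\ne0$.

The values of $\beta$ at $\eta=0$ are dense near $b_1$. By Lemma \ref{shift}, each is an endpoint of an interval of values attained by strictly convex bodies other than discs. This proves the first assertion.

For the second we keep $\eta$ small but independent of $n$. The curve is then $C^1$-close to a circle and $b$ is close to $b_1$. So the curve is simple, $0<\alpha<\pi$, and each chord line meets it only twice. The body therefore floats, by Propositions \ref{wegner} and \ref{auer}(b). Since $\Phi(0,\cdot,b_1)$ is negative and not constant, we can choose small $\eta_1,\eta_2>0$ and $0<t_1<t_2$ with
$$
\Phi(0,\eta_2,b_1)<-t_2<-t_1<\Phi(0,\eta_1,b_1).
$$
These inequalities persist for small $h$ and for $b_*$ near $b_1$. By the intermediate value theorem, a number $\beta$ near $b_1$ is attained with $\eta$ between $\eta_1$ and $\eta_2$ whenever $n$ is large and
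$$
-t_2/n\le n\beta-(2j+\tfrac12)\pi\le-t_1/n
$$
for some $j$. Apply Schmidt's theorem to the arcs $[\frac\pi2-\frac{t_i}n,\frac\pi2]$ for $i=1,2$, and subtract the two counts. For almost every $\beta$, the displayed condition then holds for infinitely many $n$. For large $n$ the curvature $1+n\eta u$ changes sign, while $\gamma=-\ri\tau_0e^{\ri s}+O(1/n)$ up to translation. After rescaling, these bodies converge to the unit disc.
\end{proof}

\section{Discussion and Open Questions}
By \eqref{main} and Theorem \ref{dense}, the densities for which the disc is the only convex solution of Ulam's problem form a nowhere dense set of positive measure. The second part of Theorem \ref{dense} shows that convexity cannot be dropped. Several questions remain.

\subsection*{Individual Densities}
We have not computed $\Gamma$ or $\delta_0$, and we cannot name a particular number outside $\calE$. Nor do we know whether the complement of $\calE$ has positive measure in every subinterval of $(0,1)$, since Theorem \ref{local} only excludes bodies close to a disc.

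\subsection*{Higher Flows}
The lower bound in \eqref{main} uses only traveling waves of the mKdV flow. Do stationary curves of the higher flows give further convex floating bodies with $\delta\ne\frac12$? Does $\delta^{-4/3}|\calE\cap(0,\delta)|$ converge as $\delta\to0$, and if so, do Wegner's curves account for the whole limit?

\subsection*{Other Geometries}
Our arguments are planar and say nothing about solids in $\R^3$. One may also ask which closed curves are fixed, up to a shift of parameter, by B\"acklund transformations in other geometries, such as the pseudoconformal geometry of \cite{CI}.

\end{document}
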